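\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\PP{\mathbb P}\def\GG{\mathbb G}
\def\fM{\mathfrak M}\def\fV{\mathfrak V}\def\fX{\mathfrak X}
\def\cO{\mathcal O}\def\cD{\mathcal D}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\hG{\widehat\Gamma}\def\Mb{\overline M}
\def\ev{\mathrm{ev}}\def\pt{\mathrm{pt}}\def\pr{\mathrm{pr}}
\def\loc{\mathrm{loc}}\def\vol{\mathrm{vol}}
\def\codim{\operatorname{codim}}

\begin{document}

\title[Approximate discs and the Gamma conjecture]{Approximate discs and the Gamma conjecture for Fano manifolds}
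\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Frobenius constants of the differential equation attached to a Fano manifold are expected to be the coefficients of its Gamma class. We prove, for every Fano manifold, that the flat section of the quantum connection given by the Gamma class decays on a half-plane at least as fast as the quantum period grows. This establishes the weak form of the modified Gamma conjecture I in all dimensions, and identifies the Frobenius constants. The proof uses no mirror: it obtains the flat section from equivariant volumes of finite-dimensional varieties of approximate holomorphic discs.
\end{abstract}
\maketitle

\section{Introduction}

Zeta values occur as connection constants of the differential equations that count rational curves. Golyshev and Zagier \cite{GZ} computed these \emph{Frobenius constants} for the Fano threefolds of Picard rank one, and found the Gamma class. Bloch and Vlasenko \cite{BV} and Kerr \cite{Kerr} explained them as periods of limiting mixed Hodge structures, and \cite[\S1]{Kerr} records the expectation that the match with the Gamma class persists in general. This is a form of Gamma conjecture I of Galkin, Golyshev and Iritani \cite{GGI}. It has been verified for Grassmannians \cite{GGI}, Fano complete intersections \cite{GI,SS,Ke}, del Pezzo surfaces \cite{HKLY} and flag varieties \cite{Ch}; see \cite{HKLS} for a recent account. Each proof starts from an explicit description of the quantum cohomology. As originally stated the conjecture is false: counterexamples appear in \cite{Rev}, where a modified conjecture is proposed and proved for toric manifolds.

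In this paper we prove the weak form of the modified conjecture for all Fano manifolds (Corollary \ref{C8}). It follows from an estimate that needs no hypothesis on the spectrum (Theorem \ref{T8}), and it gives the expected formula for the Frobenius constants (Theorem \ref{T9}). The \emph{strong} form \cite[Conj.~5.14]{Rev} asks for the same estimate on a sector slightly wider than a half-plane. We obtain the closed half-plane, and do not prove the wider statement in general.

That the Gamma class should be the equivariant volume of a space of discs is an old idea, going back to Givental's loop space picture \cite{Gi} and developed in \cite{Lu,GLO}. The difficulty is to realize it by effective finite-dimensional cycles when $X$ has obstructed rational curves and is not a complete intersection. Our construction borrows the high order contact conditions of \cite{Ga} and the finite models for arcs of \cite{Dr}.

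Here are the main objects. Let $X$ be a Fano manifold of dimension $n$, with first Chern class $c_1$ and Gamma class $\hG_X=\prod\Gamma(1+x_i)$, the $x_i$ being the Chern roots. Write $\Mb_{0,2}(X,\delta)$ for the stable maps of anticanonical degree $\delta$, with marked points $0$ and $\infty$, and $\psi$ for the cotangent class at $\infty$.

\subsection*{Flat sections}
For $\alpha\in H^{\rm ev}(X)$ put
$$s(\alpha;t)=\alpha t^{-c_1}+\sum_{\delta>0}t^\delta\,\ev_{0*}\Big(\frac{\ev_\infty^*(\alpha t^{-c_1})}{-1-\psi}\cap[\Mb_{0,2}(X,\delta)]^{\rm vir}\Big).$$
Then $z^{-\mu}s(\alpha;1/z)$ is the flat section $S(z)z^{-\mu}z^{c_1}\alpha$ of \cite{GGI}. If quantum multiplication $\hat c_1$ by $c_1$ has a simple eigenvalue $\rho$ of strictly largest real part, the flat sections decaying like $e^{-\rho t}$ form a line. Its generator is the \emph{principal asymptotic class} $A_X$, and Gamma conjecture I says that $A_X$ is proportional to $\hG_X$.

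\subsection*{Quantum period}
$G(t)=\sum G_\delta t^\delta$ is defined by $\int_X s(\pt;t)=G(-t)$. Its growth rate $T:=\limsup|\delta!\,G_\delta|^{1/\delta}$ is the \emph{A-model conifold value} of \cite{Rev}. Property $\cO_A$ says that $\rho$ exists and equals $T$.

\subsection*{Jet series}
Each subvariety $W$ of a jet space of $X$ (or of its product with $X$) has a series $s_W(\alpha;t)$, defined like $s(\alpha;t)$ but from an effective cycle instead of a virtual class. The flat section is a finite combination of these (\S\S\ref{S2}--\ref{S3}).

\subsection*{Approximate discs}
These are polynomial solutions of $F(uf)=\zeta^kg(f)$, where $F$ gives the equations of $X$. Their equivariant volumes are positive, and as $k\to\infty$ they converge to the jet series for a class $\alpha=\hG_XP(c_1)$, with $P$ an undetermined polynomial (\S\S\ref{S4}--\ref{S6}). Positivity forces decay (\S\ref{S7}), and decay on a product of $X$ with a hypersurface forces $P$ to be constant (\S\ref{S8}).

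\subsection*{Summary}
For every Fano manifold:

(1) $\|s(\hG_X;t)\|\le K|t|^Ke^{-T\,{\rm Re}\,t}$ for ${\rm Re}\,t\ge0$, $|t|\ge1$, and some $K$.

(2) Whenever $A_X$ is defined, Gamma conjecture I holds if and only if $A_X$ has nonzero rank, if and only if Property $\cO_A$ holds.

(3) Under Property $\cO_A$, the generating series of Frobenius constants is $\hG_X/\Gamma(1+c_1)$.

\medskip\noindent Conventions. The rank of a cohomology class is its part of degree zero. Chow groups have rational coefficients \cite{Kr}. We fix $b\geq1$ with $L=-bK_X$ very ample, and $r\ge1$ with $T_X\otimes L^r$ globally generated. We put $H=c_1(L)$ and $y=t^{1/b}$. The letter $d$ denotes an $L$-degree, and $Y$ is either $X$ or a point. For a bundle $\mathcal E$, $e_j(\mathcal E)$ is the product of $j+x$ over its Chern roots $x$. The constant $K$ may change from line to line, and may depend on $X$ and $W$.

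\section{Maps from thickened bubbles}\label{S2}

For $\nu\ge0$ let $\fM_\nu$ be the smooth Artin stack of the following data:
\begin{itemize}
\item a prestable curve $C$ of genus $0$, with a degree one map $\zeta\colon C\to\PP^1$ which is an isomorphism near $\infty$;
\item marked points $p_0,\dots,p_\nu$ over $\mathbb A^1$, with $\zeta(p_0)=0$;
\item a label in $b\mathbb Z_{\ge0}$ on each contracted component, or \emph{bubble}, those labelled $0$ having at least three special points.
\end{itemize}
The uncontracted component is the \emph{main} one. A \emph{tree} is a connected component of the union of the bubbles, and a \emph{side tree} is one not lying over $0$. The open substack $\fM_\nu^{\le d}$ of total label at most $d$ is of finite type. The group $\GG_m$ acts by rotating $\PP^1$, and we sign its equivariant parameter $z$ so that $T_0\PP^1$ has class $-z$.

Each node cuts off a union of bubbles, which sweeps out a Cartier divisor on the universal curve. Let $\cD$ be the sum of these divisors, each counted with its total label. The degree of $\cO(-\cD)$ on a bubble is then the label of that bubble. For integers $l_i\ge1$ put
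$$Z=r\cD+\sum_i l_i\,\zeta^{-1}(\zeta(p_i)).$$
This divisor contains all the bubbles. It is proper and of finite Tor-dimension over $\fM_\nu$, though not flat.

\begin{defn}
$\fV_\nu$ is the derived stack of pairs $(C,f\colon Z\to X)$ for which the $L$-degree of $f$ on each bubble is its label.
\end{defn}

This is open in a derived Weil restriction, so it is a derived Artin stack with relative tangent complex $R\Gamma(Z,f^*T_X)$ over $\fM_\nu$ \cite[Thm.~5.1.1]{HLP}, \cite{HKR}. In particular it is quasi-smooth and has a virtual class \cite{Kh,AP}. The \emph{open stratum}, where there are no bubbles, is a space of jets of maps to $X$ at the points $p_i$. Its dimension is the virtual dimension. We measure codimension from it, so codimensions may be negative. A cycle is \emph{unbubbled} if it is the closure of a subvariety of the open stratum.

\begin{lem}\label{L2}
\textup{(i)} Increasing an $l_i$ replaces $\fV_\nu$ by an affine bundle over it.

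\textup{(ii)} Consider the gluing map which attaches trees $\Theta_i$ at some of the marked points of a curve in $\fM_{\nu'}$. The pullback of $\fV_\nu$ is a gerbe, for a vector group, over the fibre product of $\fV_{\nu'}$ with the spaces of stable maps $\Theta_i\to X$. The virtual classes correspond.

\textup{(iii)} Let $\Gamma\subset\fV_\nu\times Y$ be unbubbled. Cut it with a Cartier divisor that depends only on $Y$ and on $(C,f)$ near the fibres through the $p_i$. Then on the generic curve of each component, every side tree carries a marked point.
\end{lem}

\begin{proof}
On a tree, $f^*T_X(-Z)\cong f^*(T_X\otimes L^r)$ is globally generated. So its $H^1$ vanishes, even after twisting down by one point.

(i) Adding a fibre to $Z$ is a square-zero extension by the restriction of $\cO(-Z)$ to that fibre. The fibre is flat over the base, and the obstruction group vanishes.

(ii) On $C'\cup\Theta$ the equation of $Z$ vanishes along $\Theta$. On $C'$ it cuts out a divisor $Z'$ of the same shape as $Z$. Thus the derived fibre of $Z$ is a square-zero extension of $Z'\cup\Theta$ by $\cO(-Z)|_\Theta(-{\rm node})[1]$. The extensions of a given map form a gerbe under $H^0(\Theta,f^*T_X(-Z-{\rm node}))$. This gerbe is smooth, so it preserves virtual classes.

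(iii) Near a curve with an unmarked side tree, $Z$ is a disjoint union, and $\fV_\nu$ is locally a product $\fV'\times\fV''$ with $\fV''$ accounting for that tree. The open stratum of $\fV''$ is a single point. Both $\Gamma$ and its divisor are therefore products with the closure of this point, and the tree is not present generically.
\end{proof}

By (i) we may enlarge the $l_i$ without comment. By (ii), each $\fV_\nu^{\le d}$ is stratified by vector group gerbes over Deligne--Mumford stacks. Hence its equivariant Chow group is generated over $\QQ[z]$ by invariant integral closed substacks.

Let $\Sigma_d\subset\fM_\nu^{\le d}$ be the smooth divisor where a single tree, of degree $d$, lies over $0$ and carries all the marked points. Call the node joining it to the main component $\infty$. The normal bundle has class $-z-\psi$. For an equivariant class $\Gamma$ on $\fV_\nu\times Y$, Lemma \ref{L2} identifies $\Gamma\cdot\Sigma_d$ with a class on $\Mb_{0,\nu+2}(X,d/b)\times Y$. We set
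\begin{align*}
S_d(\Gamma)&=(\ev_\infty\times{\rm id})_*\frac{\Gamma\cdot\Sigma_d}{-z-\psi}\Big|_{z=1}\in H^*(X\times Y),\\
s_\Gamma(\alpha;t)&=\sum_{d\ge0}y^d\,\pr_{Y*}\big(\alpha y^{-H}\cup S_d(\Gamma)\big).
\end{align*}
When $d=\nu=0$, $\Sigma_0$ means the open stratum and the denominator is omitted. For now $s_\Gamma$ is a formal series. By Lemma \ref{L2}(ii), the virtual class of $\fV_0$, placed on the graph of $\ev_0=f(p_0)$, has series $s(\alpha;t)$.

\section{Jet series}\label{S3}

\begin{lem}\label{L3}
Let $\Gamma\subset\fV_\nu\times Y$ be invariant and integral. Suppose its generic curve has trees of anticanonical degrees $\delta_i$, carrying $m_i$ marked points. Put $d=b\sum\delta_i$. Then $s_\Gamma=c\,y^ds_{\Gamma'}$, with $c\in\QQ_{\ge0}$ and $\Gamma'\subset\fV_{\nu'}\times Y$ unbubbled. Here $\nu'$ counts the side trees and the points $p_1,\dots,p_\nu$ lying on the main component. If $c\ne0$, then
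\begin{align}
\codim\Gamma'&=\codim\Gamma-\textstyle\sum(\delta_i+m_i-1),\label{E31}\\
\codim\Gamma&\ge\textstyle\sum\max(\delta_i+m_i-1,1)\ge d/2b.\label{E32}
\end{align}
\end{lem}

\begin{proof}
Lift $\Gamma$ along the gluing map for its generic trees. By Lemma \ref{L2}(ii) it comes from a cycle on a fibre product, which we push forward to $c\Gamma'$ on $\fV_{\nu'}\times Y$. The divisor $\Sigma_{d'}$, its normal bundle and $\ev_\infty$ are pulled back from $\Sigma_{d'-d}$. The one exception is when the latter is the open stratum, and then the self-intersection of $\Sigma_d$ cancels the denominator. This proves the formula for $s_\Gamma$.

Each tree has a node, of virtual codimension one, and has moduli of virtual dimension $\delta_i+m_i-2$ over $X$. This gives \eqref{E31}. A tree with $\delta_i+m_i=1$ is unmarked of degree one. Such curves sweep out a proper closed subset of $X$, since a free rational curve has degree at least two. So each such tree imposes an independent condition on $\Gamma'$, which gives \eqref{E32}.
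\end{proof}

An invariant integral unbubbled cycle on $\fV_0\times Y$ is the closure $\Gamma_W$ of an invariant subvariety $W\subset J_lX\times Y$, where $J_lX$ is a jet space. We call $s_W:=s_{\Gamma_W}$ a \emph{jet series}. When $Y$ is a point we write $v_W$ instead, and $v$ when moreover $W=J_lX$.

\begin{prop}\label{P31}
\textup{(i)} $s(\alpha;t)$ is a finite sum $\sum c_iy^{d_i}s_{W_i}(\alpha;t)$, with $c_i\in\QQ$ and $d_i\geq0$.

\textup{(ii)} $\int_Xs(\alpha;t)=v(\alpha;t)$.
\end{prop}

\begin{proof}
(ii) The virtual class of $\fV_0$ differs from the closure of the open stratum by classes $z^j[\Gamma]$, where $\Gamma$ has a generic tree and $\codim\Gamma=-j\le0$. These have series zero by \eqref{E32}.

(i) On $\fV_0^{\le2bn}\times X$, write the graph of the virtual class as a finite combination of classes $z^j[\Gamma]$, and take closures. On any $\fV_0^{\le d}\times X$ the remainder is a combination of cycles of codimension at most $n$ and generic degree greater than $2bn$. It has series zero by \eqref{E32}. Lemma \ref{L3} now expresses $s(\alpha;t)$ through finitely many unbubbled $\Gamma'\subset\fV_\nu\times X$.

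If $\nu>0$, the divisor of the function $\zeta(p_\nu)$ on $\Gamma'$ represents $-z[\Gamma']$. By Lemma \ref{L2}(iii), each side tree of each component carries one of $p_1,\dots,p_{\nu-1}$. So Lemma \ref{L3} replaces each component by an unbubbled cycle with $\nu'<\nu$. Only finitely many components contribute, by \eqref{E32}. Induction on $\nu$ finishes the proof.
\end{proof}

Jet series can be differentiated geometrically. Let $D_d$ be the divisor on $\fV_0$ where a node cuts off bubbles of total degree $d$ containing $p_0$. Let $\cL$ be the fibre of $f^*L(\cD)$ at $p_0$. Since $f^*L(\cD)$ is trivial on trees,
\begin{equation}\label{E33}
c_1(\cL)=\ev_0^*H+\sum_d d\,[D_d],\qquad c_1(\cL)|_{\Sigma_d}=\ev_\infty^*H-dz.
\end{equation}
Hence multiplication by $c_1(\cL)$ acts on series as $-y\partial_y$.

Call $\sigma=y^ds_W$ a \emph{symbol} of \emph{level} $i=\codim W+d/b$; note that $d\le bi$. A general hyperplane and \eqref{E33} give an effective divisor on $\Gamma_W$ representing $c_1(\cL)$. Its components have no side trees, by Lemma \ref{L2}(iii). Applying Lemma \ref{L3} to them gives
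\begin{equation}\label{E34}
(d-y\partial_y)\sigma=\partial\sigma,
\end{equation}
where $\partial\sigma$ is a finite nonnegative combination of symbols of level $i+1$. We regard $\partial$ as an operator on formal combinations of symbols.

\begin{prop}\label{P32}
We have $G_\delta\ge0$, and the coefficient of the symbol $y^{b\delta}v$ in $\partial^\delta v$ is at least $b^\delta\delta!\,G_\delta$.
\end{prop}

(For the nonnegativity, compare \cite{Ma}.)

\begin{proof}
Let $M_x\subset\Mb_{0,2}(X,\delta')$ be the fibre of $\ev_\infty$ over a very general point $x$. Parametrize the component through $\infty$, with the other marked point over $0$, and replace the remaining components by base points \cite{Gi}. This maps $M_x$ to a weighted projective space, and $\psi$ is the pullback of $\cO(1)$. The parametrized component is free or constant, so if it has degree $\delta_0$ it moves in $\delta_0$ dimensions. There are at most $\delta'-\delta_0$ base points away from $0$. After dividing by rescalings, the image has dimension less than $\delta'$. So on $M_x$ the class $\psi$ is nef and $\psi^{\delta'}=0$.

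For $\sigma=y^dv_W$ of level $i<\delta$, put $\Sigma=\Sigma_{b\delta-d}$. Let $c(\sigma)\ge0$ be the integral of $\psi^{\delta-1-i}$ over the fibre of $\Gamma_W\cdot\Sigma$ above a general jet at the node. In level $\delta$ put $c(y^{b\delta}v)=1$, and $c=0$ on all other symbols. We claim that
$$c(\partial\sigma)\ge(b\delta-d)\,c(\sigma).$$

Let $\Delta$ be the divisor on $\Gamma_W$ that defines $\partial\sigma$. The part $\Delta'$ of $\Delta$ contained in $\Sigma$ is at least $(b\delta-d)\,\Gamma_W\cdot\Sigma$. If $i=\delta-1$, this is the claim. If $i<\delta-1$, integrate $\psi^{\delta-2-i}$ over the general fibre of $\Delta\cdot\Sigma$. The result is zero, because $\cL$ is nonequivariantly trivial on that fibre by \eqref{E33}. The components outside $\Sigma$ contribute $c(\partial\sigma)$, by the pushforward in Lemma \ref{L3}. Since $\Sigma$ has normal class $-\psi$, the rest contribute $-\int_{\Delta'}\psi^{\delta-1-i}\le-(b\delta-d)c(\sigma)$. The claim follows.

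As $b\delta-d\ge b(\delta-i)$, we get $c(\partial^\delta v)\ge b^\delta\delta!\,c(v)$. Finally, the coefficient of $t^\delta$ in $v(\pt;t)$ is $(-1)^\delta c(v)$. Indeed, the terms of the equivariant class that are divisible by $z$ are paired with $\psi^m$ for $m\ge\delta$, and so vanish. Thus $c(v)=G_\delta$ by Proposition \ref{P31}(ii).
\end{proof}

\section{Approximate discs}\label{S4}

Embed $X$ in $\PP(V)$ by $L$. Choose a homogeneous polynomial map $F\colon V\to U$, of degree $a\ge2$, whose components generate the ideal sheaf of $X$. Its differential embeds the normal bundle $N$ in $U\otimes L^a$. Put $R=a+r$, and let $E=U\otimes{\rm Sym}^RV^\vee$ be the space of homogeneous maps $V\to U$ of degree $R$.

\begin{defn}
For integers $B\ge0$ and $k$, consider triples of polynomials
\begin{itemize}
\item $f\in V[\zeta]\setminus\{0\}$, of degree at most $B$;
\item $u\in{\rm End}(V)[\zeta]$, of degree at most $2k$, with $u(0)=1$;
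\item $g\in E[\zeta]$, of degree at most $(2a-1)k-rB$,
\end{itemize}
modulo $(f,u,g)\sim(cf,u,c^{-r}g)$. They form a vector bundle over a projective space. Let $M_B^\circ$ be the locus where $f$ has no zero, as a section of $V\otimes\cO_{\PP^1}(B)$, and
\begin{equation}\label{E41}
F(uf)=\zeta^kg(f).
\end{equation}
Let $M_B$ be its closure. For $W\subset J_lX\times Y$, let $M_{B,W}$ be the closure of the preimage of $W$ in $M_B^\circ\times Y$, under the map taking the jet of $uf$ at $0$.
\end{defn}

We always assume $k\ge K_1B+K_2$. Here $K_1$ depends only on $X$, $K_2$ also on $W$, and both are large enough for the degree inequalities used below.

\begin{rem}
Away from $0$ and the zeros of $f$, equation \eqref{E41} is no condition, because $g$ solves it. Near a zero of $f$ it forces any bubble to lie in $X$. The matrix $u$ serves to make the behaviour at $\zeta=\infty$ independent of the position of $X$.
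\end{rem}

When $f$ has no zero, $g\mapsto g(f)$ is onto. So $M^\circ_B$ is an affine bundle over the smooth variety of pairs $(f,u)$ with $F(uf)\equiv0\bmod\zeta^k$, and it is smooth over $J_lX$. Counting parameters gives
$$\dim M_B=\dim M_0-hB,\qquad h:=r\dim E+a\dim U-\dim V>0.$$

Let $\GG_m$ act so that the coefficients of $\zeta^j$ in $f$, $u$ and $\zeta^kg$ have weight $j$. The fixed points of $M_B$ lie in the copies $X_d=\{(\zeta^dx,1,0)\}$ of $X$, for $0\le d\le B$. The hyperplane class $\xi$ restricts to $H-dz$ on $X_d$. Let $\loc_d(M_{B,W})\in H^*(X\times Y)$ be the contribution of $X_d\times Y$ to the localized fundamental class, at $z=1$. It is computed from the normal cone. Put
$$\vol(M_{B,W};\tau)=\sum_{d=0}^B\pr_{Y*}\big(e^{\tau(H-d)}\loc_d(M_{B,W})\big).$$

\begin{lem}\label{L41}
For $\tau>0$, $\vol(M_{B,W};\tau)$ is a nonnegative combination of classes of subvarieties of $Y$.
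\end{lem}

\begin{proof}
Degenerate $M_{B,W}$ by the torus that scales all coordinates of $(f,u,g)$. The equivariant class is unchanged. The limit is a sum of products of a coordinate subvariety with a subvariety of $Y$.

For a coordinate projective space, $\int e^{\tau\xi}$ is a divided difference of $x\mapsto e^{\tau x}$, hence positive. A coordinate of $u$ contributes a positive constant. A coordinate of $g$ contributes $(w-r\xi)^{-1}=\int_0^\infty e^{-xw}e^{xr\xi}dx$ with $w>0$, which only averages over larger values of $\tau$.
\end{proof}

Along $X_0$ the variety $M_0$ is smooth, and
\begin{equation}\label{E42}
\loc_0(M_0)=\prod_{j=1}^{2k}j^{-(\dim V)^2}\prod_{j=1}^{k-1}e_j(N)\prod_{j=k}^{2ak}\frac{e_j(U\otimes L^a)}{e_j(E\otimes L^{-r})}.
\end{equation}

\begin{lem}\label{L42}
$\|\loc_d(M_{B,W})\|\le K^kk^{-\dim M_B}$ and $\|\loc_0(M_0)^{-1}\|\le K^kk^{\dim M_0}$.
\end{lem}

\begin{proof}
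The second bound follows from \eqref{E42}. For the first, $M_{B,W}$ is a union of components of a scheme cut out by equations of bounded degree in $O(k)$ variables. So it has degree at most $K^k$, by B\'ezout's inequality.

Pass to the normal cone along $X_d\times Y$, and degenerate further by the torus acting on the normal coordinates. We obtain a sum of coordinate subbundles over subvarieties of $X\times Y$, of total degree at most $K^k$. Each subbundle has rank $m=\dim M_B+O(1)=O(k)$. Its weights are nonzero integers of bounded multiplicity, so their product has absolute value at least $(m/K)^m\ge K^{-k}k^m$. The nilpotent parts of the Chern roots cost only a power of $k$.
\end{proof}

\section{The two ends}\label{S5}

Near $X_d$ the polynomial $f$ nearly has $d$ zeros at $0$ and $B-d$ at $\infty$. We first separate the two ends. Put
$$O_B=\loc_0(M_B),\qquad I_{d,W}(k)=\loc_d(M_{d,W})/\loc_0(M_0).$$

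\begin{prop}\label{P51}
$\loc_d(M_{B,W})=I_{d,W}(k)\cdot O_{B-d}$, and $O_B\in O_0\cdot\QQ[H]$.
\end{prop}

\begin{proof}
It is enough to show that $\loc_d(M_{B,W})=i_{d,W}\,o_{B-d}$, where $o_{B'}\in\QQ[H]$ and $o_0$ is invertible. Put $B'=B-d$.

Choose a linear form $\ell$ not vanishing at the centre $x\in X_d$, and a vector $e$ with $\ell(e)=1$. Up to scale these choices form an affine bundle over $X$, so we may compute after pulling back to it. Near $\zeta^dx$, normalize $f$ so that $\ell(f)=qq'$. Here $q$ is monic of degree $d$ with roots near $0$, while $q'(0)=1$ and $q'$ has its $B'$ roots near $\infty$.

Let $g_0$ be the coefficient of $\ell^R$ in $g$, and $\bar g$ the class of $g$ modulo $U\ell^R$. Equation \eqref{E41} determines $g_0$. It can be solved exactly when $F(uf)=\zeta^k\bar g(f)$ holds on $Z_0\sqcup Z_\infty$, where
$$Z_0=k[0]+R\,{\rm div}(q),\qquad Z_\infty=R\,{\rm div}(q').$$
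This condition involves only the restrictions of $u$ to $Z_0\sqcup Z_\infty$ and of $\bar g$ to $R\,{\rm div}(qq')$. These can be prescribed freely. So the solutions form an affine bundle over the space of restricted data. Its fibre has $u$-weights from $k+Rd$ to $2k-RB'$, and $\bar g$-weights from $k+(R+r)d$ to $2ak-(R+r)B'$. Its Euler class is thus a unit of $\QQ[H]$ depending on $d$, times another depending on $B'$.

Partial fractions give $f=qq'x'+q'w_1+\zeta qw_2$. Here $\ell(x')=1$, the $w_i$ take values in $\ker\ell$, $\deg w_1<d$ and $\deg w_2<B'$. Put
\begin{align*}
f_0&=qx'+w_1,&\Lambda_0&=q'+\zeta w_2\otimes\ell,\\
f_\infty&=q'e+\zeta w_2,&\Lambda_\infty&=q+(qx'-qe+w_1)\otimes\ell.
\end{align*}
Then $f\mapsto(f_0,f_\infty)$ is a local isomorphism, and $f=\Lambda_0f_0=\Lambda_\infty f_\infty$. The matrix $\Lambda_0$ is invertible on $Z_0$, with $\Lambda_0(0)=1$, and $\zeta^{-d}\Lambda_\infty$ is invertible on $Z_\infty$. Both preserve $\ell$ up to a scalar.

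Replace $(f,u,\bar g)$ by $(f_0,u\Lambda_0,\bar g\circ\Lambda_0)$ on $Z_0$, and likewise on $Z_\infty$. This identifies the space of restricted data, equivariantly, with a product of two germs. It respects the condition that $f$ have no zero, and hence respects closures. The first germ carries the condition $W$ and does not depend on $B'$. The second, including its weights, depends only on $B'$ and $(\ell,e)$. Its localized class is therefore pulled back from the variety of pairs $(\ell,e)$, which has the cohomology of $\PP(V)$. So it lies in $\QQ[H]$, and it equals $1$ when $B'=0$.
\end{proof}

We never need to compute the end at $\infty$. The end at $0$ gives the jet series.

\begin{prop}\label{P52}
If $b\nmid d$, then $I_{d,W}=0$. Otherwise $(k+rd)^{n+\dim E}I_{d,W}(k)$ is a polynomial in $k$, and as $k\to\infty$,
$$I_{d,W}(k)=k^{(h+1/b)d}\big(S_d(\Gamma_W)+O(1/k)\big).$$
\end{prop}

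\begin{proof}
The case $d=0$ is immediate, so let $d>0$.

\emph{Step 1: a resolution.} Let
$$\cN=\{g\in E\otimes L^{-r}:\ g(x)\in N_x\},$$
a vector bundle on $X$. Consider quadruples $(x,u,g,\vartheta)$ with $x\in V\setminus\{0\}$, and with $u$ invertible if $\vartheta=0$. Let $\cP$ be the closure of the locus $\{\vartheta\ne0,\ F(ux)=\vartheta g(x)\}$ among these.

Near a point with $\vartheta=0$, write $F=(F',\Psi F')$, with $F'$ a minimal set of local equations, and correspondingly $g=(g',g'')$. Then $\cP$ is given by $F'(ux)=\vartheta g'(x)$ and $g''(x)=\Psi(ux)g'(x)$. Since $g\mapsto g(x)$ is onto, $\cP$ is smooth over the $\vartheta$-line. Its fibre at $0$ consists of the points where $(ux,g\circ u^{-1})$ lies in $\cN$.

Now replace $f$ by a stable map $C\to\PP(V)$ of degree $d$, with $C\in\fM_0$. The polynomial is recovered by multiplying by the equation $s_\cD$ of $\cD$, and \eqref{E41} becomes
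$$F(uf)=\vartheta\,g(f),\qquad\vartheta=\zeta^ks_\cD^{\,r}.$$
Let $\widetilde M$ be the space of $(C,f,u,g)$ which take values in $\cP$. Over a neighbourhood of $X_d$ it maps properly to the space of triples, and its locus without bubbles is $M_d^\circ$. As $\vartheta$ vanishes on the bubbles, they map to $X$. So the preimage of $X_d$ is $\Mb_{0,2}(X,d/b)$, which is empty unless $b\mid d$.

\emph{Step 2: smoothness.} Let $\fX\to\fV_0$ be the total space of the perfect complex $R\Gamma(Z,f^*\cN(-r\cD))$. It does not depend on $k$. It has a second $\GG_m$-action, scaling the fibres, with parameter $\lambda$. Since $\vartheta$ vanishes on $Z$, restricting $(uf,g\circ u^{-1})$ to $Z$ gives a map $\widetilde M\to\fX$, which is equivariant for $\lambda=kz$.

We claim that this map is smooth at the fixed points. Both sides are spaces of sections of smooth morphisms, so we must show that the sheaf of infinitesimal deformations killed by restriction to $Z$ has no $H^1$. Put $\dot\phi=\dot f+\dot uf$. The subsheaf where $\dot\phi=\dot g=0$ is pulled back from a sum of line bundles on $\PP^1$ of degrees $2k-1$ and $-1$, so it has no $H^1$. The quotient is $\mathcal T(-Z)$, where $\mathcal T$ is the bundle of pairs $(\dot\phi,\dot g)$ satisfying the linearized equations of $\cP$.

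On the main component, $\mathcal T$ is a sum of line bundles of degree at least $k-rd$, and $Z$ has degree $rd+l_0$. On the tree, $\mathcal T(-Z)$ is an extension of the pullbacks of $T_X\otimes L^r$, of $N\otimes L^{2r}$, and of $U\otimes\ker({\rm Sym}^RV^\vee\to L^R)\otimes L^r$. These are globally generated. Hence $H^1(C,\mathcal T(-Z))=0$, and the claim follows.

Let $\Gamma^+\subset\fX\times Y$ be the closure of the preimage of $W$, a vector bundle over $W$. By smoothness, its pullback to $\widetilde M\times Y$ is the closure of its part without bubbles. So it maps birationally onto $M_{d,W}$ near $X_d$, and we may use it to compute $\loc_d$.

\emph{Step 3: localization.} The fixed locus lies in $\Sigma_d$, so we intersect with $\Sigma_d$ and divide by $-z-\psi$. The proof of Lemma \ref{L2}(ii) applies to $\fX$, by the global generation just noted. It shows that $\Gamma^+\cdot\Sigma_d$ is pulled back from the cone
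$$\mathfrak Y=\{(f,g):\ f\in\Mb_{0,2}(X,d/b),\ g\in H^0(f^*(\cN\otimes L^r))\}.$$
This cone lies in the bundle $E\otimes\cL^{-r}$, whose Chern roots are $\lambda+rdz-rH$. Let $\eta(\lambda)$ be the localization of the class along the vertex. Then $(\lambda+rdz)^{n+\dim E}\eta$ is a polynomial in $\lambda$.

The fibres of $\widetilde M|_{\Sigma_d}\to\mathfrak Y$ consist of the nonconstant coefficients of $u$ and $g$ on the main component. Their tangent spaces are those of $M_0$, with $\zeta^k$ replaced by $\zeta^{k+rd+1}$ and the top degrees unchanged. Comparing with \eqref{E42},
$$I_{d,W}(k)=\prod_{j=k}^{k+rd}e_j(\cN)\cdot(\ev_\infty\times{\rm id})_*\frac{\eta(k)}{-1-\psi}.$$
This proves polynomiality.

To find the leading term, present the complex defining $\fX$ by vector bundles over $\fV_0^{\le d}$. Then $\Gamma^+$ becomes a cone over $\Gamma_W$, generically linear. Its class is a polynomial in $\lambda$ with leading coefficient $[\Gamma_W]$. After intersecting with $\Sigma_d$, this class differs from $\eta$ by Euler classes of bundles of scaling weight one, which are monic in $\lambda$. So $I_{d,W}(k)=k^m(S_d(\Gamma_W)+O(1/k))$, where $m$ is fixed by homogeneity. With $z$ and $\lambda$ restored, $I_{d,W}$ has degree $\codim W+hd$, and $S_d(\Gamma_W)$ has degree $\codim W-d/b$. Hence $m=(h+1/b)d$.
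\end{proof}

\section{Euler's limit}\label{S6}

Polynomiality in $k$ turns the crude bound of Lemma \ref{L42} into a uniform one.

\begin{lem}\label{L6}
For $d\ge1$ and $k\ge K_1d+K_2$,
$$\|I_{d,W}(k)\|\le K^d\,d^{-d/b}\,k^{(h+1/b)d}.$$
In particular the jet series converge for all $t\neq0$.
\end{lem}

\begin{proof}
The polynomial of Proposition \ref{P52} has degree at most
$$m=(h+1/b)d+n+\dim E.$$
At the first $m+1$ admissible integers we have $k\asymp d$, so Lemma \ref{L42} bounds it there by $K^dd^{hd}$. Lagrange interpolation then bounds it by $K^dd^{hd}(k/d)^m$ at every admissible $k$. Now divide by $(k+rd)^{n+\dim E}$.
\end{proof}

Call a class \emph{pseudoeffective} if it lies in the closed convex cone spanned by the classes of subvarieties.

\begin{thm}\label{T6}
There is a nonzero class $\alpha=\hG_XP(c_1)$, with $P$ a real polynomial, such that $s_W(\alpha;t)$ is pseudoeffective for all $W$ and all $t>0$.
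\end{thm}

\begin{proof}
Put $\varepsilon=1/(2K_1)$, $y_k=k^{1/2b}$ and $\theta_k=y_kk^{-h-1/b}$. Define
$$\alpha_{k,d}=y_k^H\sum_{B\le\varepsilon k-d}\theta_k^BO_B,\qquad\alpha_k=\alpha_{k,0}.$$
All weights at $X_0$ are positive, so every $O_B$ has nonnegative rank. Taking the rank as a lower bound for the norm, we get $\|\alpha_k\|\ge{\rm rk}\,O_0>0$. Lemma \ref{L42} then gives
\begin{equation}\label{E61}
\theta_k^B\|O_B\|\le K^kk^{-B/2b}\|\alpha_k\|.
\end{equation}

By Proposition \ref{P51} and \eqref{E42}, $\alpha_k$ is $\prod_{0<j<k}e_j(N)$ times a polynomial in $H$. Euler's limit formula says that
$$\prod_{0<j<k}(1+x/j)=\frac{k^x}{\Gamma(1+x)}\big(1+O(1/k)\big).$$
Now $c_1(N)$ is a multiple of $H$, and $\hG(N)\hG_X=\Gamma(1+H)^{\dim V}$. Hence $\alpha_k\in\hG_X(1+O(1/k))\RR[H]$. Along a subsequence, $\alpha_k/\|\alpha_k\|$ tends to a class $\alpha$ of the stated form. This subsequence does not depend on $W$.

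Fix $y>0$ and put $\tau=\log(y_k/y)$, which is positive for large $k$. By Proposition \ref{P51},
$$\sum_{B\le\varepsilon k}\theta_k^B\vol(M_{B,W};\tau)=\sum_{d\le\varepsilon k}y^d\,\pr_{Y*}\Big(\frac{I_{d,W}(k)}{k^{(h+1/b)d}}\;\alpha_{k,d}\,y^{-H}\Big).$$
The left side is pseudoeffective by Lemma \ref{L41}. Divide by $\|\alpha_k\|$. By \eqref{E61}, $\alpha_{k,d}/\|\alpha_k\|\to\alpha$ uniformly for $d\le\varepsilon k/2$. For larger $d$ this quotient is at most $K^k$, and the factor $d^{-d/b}$ in Lemma \ref{L6} makes those terms negligible. By Proposition \ref{P52} and dominated convergence, the right side tends to $s_W(\alpha;t)$.
\end{proof}

\section{Decay}\label{S7}

\begin{thm}\label{T7}
For the class $\alpha$ of Theorem \ref{T6},
$$\|s(\alpha;t)\|\le K|t|^Ke^{-T\,{\rm Re}\,t}\qquad({\rm Re}\,t\ge0,\ |t|\ge1).$$
\end{thm}

\begin{proof}
Evaluate all symbols at $\alpha$, so that they are pseudoeffective for $t>0$. Let $\sigma=y^ds_W$ have level at most $j$. By \eqref{E34},
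\begin{equation}\label{E71}
b\,(j-t\partial_t)\sigma=\partial\sigma+(bj-d)\sigma
\end{equation}
is a nonnegative combination of symbols of level at most $j+1$. If $i=\codim W$, it follows that
$$t^{i+m}(-\partial_t)^m(t^{-i}s_W)=\prod_{j=i}^{i+m-1}(j-t\partial_t)\,s_W$$
is pseudoeffective for every $m$. Let $\varphi$ be a linear form which is nonnegative on the pseudoeffective cone. By Bernstein's theorem,
\begin{equation}\label{E72}
\varphi(s_W)=t^i\int_0^\infty e^{-tw}d\mu(w)
\end{equation}
for a positive measure $\mu$. We show in three steps that $\mu$ is supported on $[T,\infty)$. Equivalently, $\varphi(s_W)=O(t^Ke^{-Tt})$ as $t\to+\infty$. The derivative then satisfies such a bound too.

\emph{The series $v$.} By \eqref{E71} and Proposition \ref{P32}, $(-\partial_t)^\delta v\ge\delta!\,G_\delta\,v$. Letting $t\to\infty$, we see that the least point $w_0$ of the support satisfies $w_0^\delta\ge\delta!\,G_\delta$. This holds for every $\delta$, so $w_0\ge T$.

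\emph{The series $v_W$.} We use induction on $\codim W$. A proper subvariety $W\subset J_lX$ is a component of the divisor of a homogeneous section $\Pi$ of $L^m$, on an invariant variety $W'$ of one larger dimension. Let $w$ be the weight of $\Pi$; we may take $m\ge w$. Locally on $\fV_0$, the function $\zeta$ is the product of a coordinate at $p_0$ with an equation of $\sum D_d$. So $\Pi$ has poles of order at most $w$ along each $D_d$. By \eqref{E33}, the class $mc_1(\cL)+wz$ is therefore represented on $\Gamma_{W'}$ by an effective divisor containing $\Gamma_W$. Lemmas \ref{L2}(iii) and \ref{L3} now give
$$0\le v_W\le(w-my\partial_y)v_{W'},$$
which completes the induction.

\emph{The series $s_W$.} The norm of a pseudoeffective class on $X$ is bounded by a constant times the sum of its degrees against the powers of $H$. Cut $W$ by very general hyperplanes of $Y=X$, and project to $J_lX$. This expresses $\int_XH^ps_W$ as a finite combination of series $v_{W'}$.

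So all the measures are supported on $[T,\infty)$. The forms $\varphi$ span the dual of $H^*(X,\RR)$, because the pseudoeffective cone contains no line. Hence \eqref{E72} gives the estimate for each $s_W$ on ${\rm Re}\,t\ge1$. Proposition \ref{P31}(i) gives it for $s(\alpha;t)$. It extends to the strip $0\le{\rm Re}\,t\le1$ by the differential equation, whose coefficients are bounded for $|t|\ge1$ after conjugating by $t^\mu$.
\end{proof}

\section{The Gamma class}\label{S8}

For $\gamma\in H^{\rm ev}(X)$, let $\theta_\gamma(t)$ be the dual flat section, defined by $\theta_\gamma(t)(s(\beta;t))=\int\gamma\beta$. We recall the standard asymptotics \cite[\S3]{GGI}. Suppose that $\hat c_1$ has a simple rightmost eigenvalue $\rho$. Let $\rho'<\rho$ exceed the real parts of the other eigenvalues. Then as $t\to+\infty$:
\begin{itemize}
\item $s(\alpha;t)=O(e^{-\rho't})$ exactly when $\alpha$ is a multiple of $A_X$;
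\item $\theta_\gamma(t)=O(e^{\rho't})$ exactly when $\int\gamma A_X=0$;
\item otherwise $\theta_\gamma(t)(1)$ has exponential growth rate $\rho$.
\end{itemize}

\begin{thm}\label{T8}
For every Fano manifold $X$ there is a constant $K$ with
$$\|s(\hG_X;t)\|\le K|t|^Ke^{-T\,{\rm Re}\,t}\qquad({\rm Re}\,t\ge0,\ |t|\ge1).$$
\end{thm}

\begin{proof}
Let $X'\subset\PP^m$ be a smooth hypersurface of large even degree $m$, with first Chern class $c_1'$. By Givental's mirror theorem \cite{Gi}, its quantum period is
$$G'(t)=e^{-m!\,t}\sum_d\frac{(md)!}{d!^{\,m+1}}t^d.$$
Moreover $T'=m^m-m!$ is a simple eigenvalue of $\hat c_1'$, and the only other eigenvalue is $-m!$. Gamma conjecture I holds for $X'$ \cite{GI,SS}, \cite[Cor.~1.3]{Ke}.

Flat sections of $X\times X'$ are sums of tensor products, and its quantum period is $GG'$. All these periods have nonnegative coefficients, and $t^{-1}\log G'(t)\to T'$. So the growth rate for $X\times X'$ is $T+T'$. Theorem \ref{T7} provides a nonzero class
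$$\alpha=\hG_X\hG_{X'}P(c_1+c_1')$$
whose flat section satisfies the estimate with exponent $T+T'$.

Take $\gamma\in H^{\rm ev}(X')$ with $\int\gamma\hG_{X'}=0$, so that $\theta_\gamma(t)=O(e^{(1-m!)t})$. Contracting with it, we find that the flat section on $X$ of the class $\int_{X'}\gamma\alpha$ is $O(e^{-(m^m-2)t})$. The decay rates of nonzero flat sections on $X$ are bounded, so for large $m$ this class is zero. Hence $\alpha=\alpha_0\otimes\hG_{X'}$ for some $\alpha_0$.

Thus $P(c_1+c_1')$ does not involve $c_1'$. Its coefficient of $c_1'$ is $P'(c_1)$, which must vanish. Since $c_1^n\ne0$, the class $P(c_1)$ is a constant, and this constant is nonzero because $\alpha\neq0$.

So $s(\hG_X;t)\otimes s(\hG_{X'};t)$ satisfies the estimate with exponent $T+T'$. The second factor is the recessive solution for a simple eigenvalue, and the other eigenvalue is real. Its asymptotic expansion is therefore valid on the closed right half-plane, where its norm is at least $K^{-1}|t|^{-K}e^{-T'{\rm Re}\,t}$. Dividing gives the theorem.
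\end{proof}

\begin{cor}\label{C8}
Let $X$ be a Fano manifold for which $\hat c_1$ has a simple rightmost eigenvalue $\rho$. The following are equivalent:
\begin{itemize}
\item[\textup{(a)}] $A_X$ is proportional to $\hG_X$;
\item[\textup{(b)}] $A_X$ has nonzero rank;
\item[\textup{(c)}] $T=\rho$.
\end{itemize}
In particular, the weak form of the modified Gamma conjecture I of \cite{Rev}, which is the implication \textup{(c)}$\Rightarrow$\textup{(a)}, holds for all Fano manifolds.
\end{cor}

\begin{proof}
Theorem \ref{T8} gives (c)$\Rightarrow$(a), and (a)$\Rightarrow$(b) is clear. If (b) holds, then $G(t)=\theta_\pt(t)(1)$ has exponential growth rate $\rho$. Since its coefficients are nonnegative, this rate is $T$.
\end{proof}

\begin{rem}
In the counterexamples of \cite{Rev}, $A_X$ is the class attached to a sheaf supported on a divisor. Corollary \ref{C8} says that the original conjecture can fail only through such a vanishing of the rank.
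\end{rem}

\section{Frobenius constants}\label{S9}

Let $J(t)=\sum J_\delta t^{\delta+c_1}$ be the $J$-function, characterized by $\int\gamma J(t)=\theta_\gamma(t)(1)$. Its regularization, and that of the quantum period, are
$$\Phi(w)=\sum_\delta J_\delta\,(c_1+1)\cdots(c_1+\delta)\,w^{\delta+c_1},\qquad A(w)=\sum_\delta\delta!\,G_\delta w^\delta.$$
Put $c=1/T$, and write $T_c$ for the monodromy around $c$, reached along the positive real axis.

\begin{thm}\label{T9}
If $X$ has Property $\cO_A$, then
$$(T_c-I)\Phi=\frac{\hG_X}{\Gamma(1+c_1)}\,(T_c-I)A.$$
\end{thm}

\begin{proof}
By Corollary \ref{C8} we may take $A_X=\hG_X$. For any $\gamma$, the class $\gamma-(\int\gamma\hG_X)\pt$ pairs to zero with $\hG_X$. Hence $J(t)-\hG_XG(t)=O(e^{\rho't})$ for some $\rho'<T$. So
$$\Gamma(1+c_1)\Phi(w)-\hG_XA(w)=\int_0^\infty e^{-x}\big(J-\hG_XG\big)(wx)\,dx$$
is holomorphic in a neighbourhood of $(0,c]$.
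\end{proof}

Suppose in addition that $H^{\rm ev}(X,\QQ)=\QQ[c_1]$, and write $s$ for $c_1$. The regularized quantum differential equation is then a left multiple, by $w\,d/dw$, of an operator of order $n$. As in \cite{GZ}, $\Phi$ is the Frobenius deformation of this operator modulo $s^{n+1}$. In the notation of \cite{BV,Kerr}, Theorem \ref{T9} reads
$$\kappa(s)\equiv\frac{\hG_X}{\Gamma(1+s)}\pmod{s^{n+1}}.$$
When the operator comes from a variation of Hodge structure as in \cite{Kerr}, the first $n$ coefficients of $\kappa(s)^{-1}$ are the periods of its limiting mixed Hodge structure. These periods are therefore polynomials in $\zeta(2),\dots,\zeta(n-1)$, with coefficients given by the Chern numbers of $X$.

\begin{example}
For a threefold the formula is
$$\kappa(s)\equiv1-\zeta(2)c_2+\zeta(3)(c_1c_2-c_3).$$
The threefold $V_{12}$ has $c_1^3=12$, $c_1c_2=24$ and $c_3=-10$. So $\kappa_1=0$, $\kappa_2=-2\zeta(2)$ and $\kappa_3=\frac{17}6\zeta(3)$. These are the values found in \cite{GZ} for Ap\'ery's operator.
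\end{example}

\end{document}
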